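\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OK}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{K-stability and GIT for quartic hypersurfaces}
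\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the K-moduli space of quartic hypersurfaces in every dimension $n\geq7$. It is the $\Proj$ of the ring of invariants whose multiplicity along the squares of quadrics is at least $\frac{2(n+1)}{3(n+2)}$ times their degree. This rests on a structure theorem: every K-semistable limit of smooth quartics is a $(2,2,4)$ complete intersection in $\PP(1^{n+2},2^2)$. We also prove that the structure theorem fails for $n=3,4,5$. Only $n=6$ is left undecided.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main result}

K-semistable Fano varieties of fixed dimension and volume have a projective good moduli space. To identify it for a given family, one must find out which degenerations occur. For cubic hypersurfaces the K-moduli space is the GIT quotient. This is due to Liu--Xu \cite{LX} for threefolds and Liu \cite{Liu} for fourfolds. In all higher dimensions it was proved by Pan--Wu \cite{PW} and, independently, by Kong--Shen--Zhao--Zhao \cite{KSZZ}.

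We treat the next degree. The square of a smooth quadric is GIT-polystable, so for quartics the two moduli spaces differ. We show that from dimension seven on, one vanishing condition along these squares accounts for the whole difference.

Let $\mathcal M^K_{\mathrm{quartic}}$ be the closure of the locus of K-semistable smooth quartic $n$-folds in the K-moduli stack, and let $M^K_{\mathrm{quartic}}$ be its good moduli space. It is nonempty, because the Fermat quartic is K-stable \cite{Zhuang}. In the space of quartic forms in $n+2$ variables, let $\Sigma$ be the locus of squares. Put
\[
\mathcal I=\bigoplus_{j\geq0}\mathcal I_j,\qquad
\mathcal I_j=\Bigl\{\mathrm{SL}_{n+2}\text{-invariants }\Psi\text{ of degree }j\ \Big|\ \mult_\Sigma\Psi\geq\frac{2(n+1)}{3(n+2)}\,j\Bigr\}.
\]

\begin{theorem}\label{thm:main}
Let $n\geq7$. A quartic $V(f)\subset\PP^{n+1}$ is K-semistable if and only if $\Psi(f)\neq0$ for some $\Psi\in\mathcal I_j$ with $j>0$. Moreover,
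\[
M^K_{\mathrm{quartic}}\cong\Proj\mathcal I,
\]
and $\mathcal M^K_{\mathrm{quartic}}$ is a smooth connected component of the K-moduli stack.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:atlas} gives a smooth atlas consisting of weighted complete intersections, and hence the last assertion. Proposition~\ref{prop:invariants} computes the sections of the CM line bundle on this atlas and their common z\'eros. Both depend on Theorem~\ref{thm:limits}(1).
\end{proof}

\subsection{Proof strategy}

Let $X$ be a limit of smooth quartics and $L$ the limit of the hyperplane class. We say that $X$ is \emph{of type $(2,2,4)$} if
\[
\bigoplus_kH^0(X,kL)\cong\C[x_0,\dots,x_{n+1},y_1,y_2]/(Q_1,Q_2,F),
\]
where $\deg x_i=1$, $\deg y_i=2$, and the equations have degrees $2,2,4$. Quartic hypersurfaces and double covers of quadrics branched in a quartic section are of this type.

\begin{theorem}\label{thm:limits}
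\leavevmode
\begin{enumerate}
\item If $n\geq7$, every K-semistable $\Q$-Gorenstein limit of smooth quartic $n$-folds is of type $(2,2,4)$.
\item If $n\in\{3,4,5\}$, some such limit is not of type $(2,2,4)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $e\geq1$ be the codimension of the image $W\subset\PP^{n+1}$ of $|L|$. For K-polystable $X$, Propositions~\ref{prop:e1} and~\ref{prop:e2} settle $e=1,2$, and Propositions~\ref{prop:e3} and~\ref{prop:remaining} rule out $e\geq3$. Proposition~\ref{prop:atlas} passes from polystable to semistable limits. Part (2) is proved in Section~\ref{sec:low}.
\end{proof}

For quartics the class $L$ need not be Cartier, and $W$ can have dimension $n-1$. We therefore study the section ring through its subalgebras. When $e=1$, Gr\"unbaum's inequality shows that the canonical form is regular on every subalgebra of large volume, and this determines the ring. When $e=2$, adjoint forms on $W$ give vector fields on $X$. The resulting $\mathbb G_m$-action again determines the ring.

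When $e\geq3$, we differentiate the linear relations among the adjoint forms and contradict semistability of the canonical extension of $T_X$. One possibility survives: $n\leq9$ and $W$ is a del Pezzo variety of degree five. In that case the smoothing gives equations for $X$, from which we find a destabilizing valuation.

We do not know the answer for $n=6$. The bound $n\geq7$ enters through Lemma~\ref{lem:net}, whose analogue fails for the sixfold $\PP^3\times\PP^3$.

\subsection{Related earlier work}

Abban--Cheltsov--Kasprzyk--Liu--Petracci \cite{ACKLP} found the limits of type $(2,2,4)$ for quartic threefolds. They showed that both variables of weight two are needed, and that the locus where both are needed is closed. K\"ahler--Einstein metrics on smooth quartics of higher dimension are studied by K.~Liu and H.~Xu \cite{KLHX}. Blowing up the double quadric goes back to Shah's work on quartic surfaces \cite{Shah}. Our example for $n=3$ comes from a wall found by Ascher--DeVleming--Liu \cite{ADL}.

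The study of the limiting linear system is due to \cite{LX,Liu}. From \cite{PW} we take the use of tangent-sheaf semistability and adjunction when the image has small dimension, and the mixed-intersection bound for $S$-invariants. Semistability is combined with jet filtrations by Lyu--Zhang \cite{LyuZhang}. The volume estimate along a fiber in Lemma~\ref{lem:net} is of the kind used by Li--Miao \cite{LiMiao}.

\section{Preliminaries}

We work over $\C$ and put $r=n-2$ and $N=n+1$. The \emph{volume} of a graded algebra $R'$ of dimension $p$ is $\lim(p-1)!\dim R'_k/k^{p-1}$.

\subsection{K-stability and K-moduli}

For a prime divisor $G$ over $X$, let $A_X(G)$ be its log discrepancy and $S_L(G)=(L^n)^{-1}\int_0^\infty\vol(L-uG)\,du$.

\begin{theorem}\label{thm:known}
The following facts are known.
\begin{enumerate}
\item \textup{\cite{Fujita,Li}} If $X$ is K-semistable and $-K_X\sim rL$, then $A_X(G)\geq rS_L(G)$ for all $G$. The same holds for log Fano pairs.
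\item \textup{\cite{LXZ}} The K-moduli stacks of $\Q$-Fano varieties and of log Fano pairs are of finite type and have projective good moduli spaces, on which the CM line bundle is ample. Their closed points are the K-polystable objects.
\item \textup{\cite{ABHLX}, \cite{LXZ}, \cite[Theorems A and B]{DGP}} If $X$ is K-polystable, then $\Aut X$ is reductive, and both $T_X$ and its canonical extension by $\OK_X$ are slope semistable with respect to $-K_X$.
\item \textup{\cite{LZ,Zhuang}} A crepant finite Galois cover of a log Fano pair is K-semistable if and only if the pair is.
\item \textup{(Xu; see \cite[Theorem 1.3]{Hattori})} Among polarized families over a curve that agree away from one point, a $\Q$-Gorenstein family with K-semistable $\Q$-Fano fiber at that point has the least CM degree.
\end{enumerate}
\end{theorem}

\subsection{Quartic limits}

Let $\mathcal X$ be a $\Q$-Gorenstein family of K-semistable $\Q$-Fano varieties over the local ring $O$ of a smooth curve, with parameter $t$. Suppose that its generic fiber is a smooth quartic $V(f)$, and let $X$ be its special fiber. The closure $\mathcal L$ of a hyperplane section satisfies $-K_{\mathcal X}\sim r\mathcal L$, since $X$ is integral and principal. So the sheaves $\OK(k\mathcal L)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM} and restrict to $\OK_X(kL)$ for a Weil divisor $L$ with $-K_X\sim rL$. Put
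\[
\mathcal R=\bigoplus_kH^0(\mathcal X,k\mathcal L),\qquad R=\bigoplus_kH^0(X,kL).
\]
Kawamata--Viehweg vanishing gives $\mathcal R/t=R$. Hence $R$ has Hilbert series $(1-z^4)/(1-z)^{n+2}$ and volume $L^n=4$.

Put $V=R_1$, and let $\Lambda=\C[V]\subset R$ be the coordinate ring of $W$. For $0\neq x\in V$, let $\eta_x$ be a rational $n$-form on $X$ with divisor $-r\dv(x)$. The canonical module of $R$ is generated by the form $\Omega=x^r\eta_x\wedge dx/x$, of degree $r$. This form is the reduction of an $O[1/t]$-multiple of $\Res(dx_0\cdots dx_{n+1}/f)$.

\emph{In Sections \ref{sec:estimates}--\ref{sec:lower} we assume that $X$ is K-polystable and $n\geq7$.}

\section{Slope and volume estimates}\label{sec:estimates}

\subsection{Principal parts}

Put $\deg\mathcal G=c_1(\mathcal G)\cdot L^{n-1}/L^n$. In computing degrees we discard subsets of codimension two. Let $\mathcal P$ be the sheaf of first principal parts of $L$:
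\[
0\to\Omega^1_X(L)\to\mathcal P\to\OK_X(L)\to0.
\]
It is a twist of the dual of the canonical extension, so it is semistable of slope $3/N$. The sheaf $T_X$ is semistable of slope $r/n$, and $\Sym^j\Omega^1_X$ is semistable of slope $-jr/n$.

\begin{lemma}\label{lem:jets}
Let $D$ be a Weil divisor and let $U\subset H^0(X,D)$ have dimension $g\geq1$. Then $\deg D\geq\frac{g-1}{g}\cdot\frac rn$. If $X\dashrightarrow\PP^{g-1}$ is not dominant, then $\deg D\geq r/n$. If $D=L$ and $\dim\C[U]=p$, then
\[
(g-p)(1-4/n)\leq3p/N.
\]
\end{lemma}

\begin{proof}
Filter $U\otimes\OK_X$ by the kernels of the jet maps. The $j$-th quotient, of rank $e_j$, embeds in $\Sym^j\Omega^1_X(D)$. Hence $0\leq\sum e_j(\deg D-jr/n)$. Here $e_0=1$ and $e_1$ is the dimension of the image, which gives the first two claims. If $D=L$, the kernel of $U\otimes\OK_X\to\mathcal P$ has rank $g-p$ and slope at most $1-2r/n$. The image has rank $p$ and slope at most $3/N$, and the two degrees add up to zero.
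\end{proof}

For $U\subset V$ with $\dim\C[U]=p$, let $W_U=\Proj\C[U]$. Let $E_U\subset\mathcal P$ be the saturation of the image of $U\otimes\OK_X$; it has rank $p$. A \emph{model} of $W_U$ is a smooth projective variety $B$ with a generically finite morphism onto $W_U$, together with a factorization $\phi\colon X\dashrightarrow B$ of the map to $W_U$. We write $H$ for the hyperplane class and its pullbacks.

Let $0\neq\omega\in H^0(B,K_B+jH)$ with $j\geq1$. For $0\neq x\in U$, with first jet $j^1x$, the expression $x^{j-1}\,j^1x\wedge\phi^*(\omega/x^j)$ does not depend on $x$. It defines a regular section of $(\det E_U)((j-p)L)$, as one sees by choosing $x$ to generate $H$ locally. Its zero divisor $D$ therefore satisfies
\begin{equation}\label{eq:forms}
p-j+\deg D=\deg E_U\leq3p/N.
\end{equation}

\begin{corollary}\label{cor:rank}
We have $e\leq4$. If $n\geq9$, then $e\leq3$ and every quadric containing $W$ has rank at least five.
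\end{corollary}

\begin{proof}
Lemma~\ref{lem:jets} with $U=V$ gives $e\leq3n/(n-2)$. Suppose that $n\geq9$ and that a quadratic relation of rank at most four has $U$ as its space of variables. By Lemma~\ref{lem:jets}, $W_U$ has codimension one, so it is that smooth quadric. Then \eqref{eq:forms} with $j=p-1$ gives $1\leq9/N$, which is false.
\end{proof}

\subsection{Divisors over the limit}

\begin{lemma}\label{lem:net}
No prime divisor $G\subset X$ satisfies $h^0(L-G)\geq3$. In particular, $|L|$ has no fixed divisor.
\end{lemma}

\begin{proof}
Resolve a net in $|L-G|$. Let $P$ be the pullback of $L$, let $M$ be the moving part, and put $\sigma_i=P^{n-i}M^i/4$. As in \cite{PW}, integrating $\vol(P-uG)\geq((1-u)P+uM)^n$ gives $NS_L(G)\geq1+\sigma_1+\sigma_2$. Thus $\sigma_1+\sigma_2\leq3/r$. Since $r/n>3/r$, Lemma~\ref{lem:jets} shows that the net dominates $\PP^2$. So $\sigma_2>0$ and $\sigma_1\geq2r/(3n)$. This is a contradiction for $n\geq8$.

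Let $n=7$. A component $\Phi$ of a general fiber over $\PP^2$ has trivial normal bundle. Vanishing to order $j$ along $\Phi$ therefore imposes at most $\binom{j+1}2h^0(\Phi,kP)$ conditions on $|kP|$. For the exceptional divisor $G'$ of its blowup we get $\vol(P-uG')\geq4(1-21\sigma_2u^2)$. Hence
\[
\tfrac23(21\sigma_2)^{-1/2}\leq S_L(G')\leq\tfrac25,
\]
so $\sigma_2\geq\frac{25}{189}$. But $\frac{10}{21}+\frac{25}{189}>\frac35$.
\end{proof}

For a prime divisor $G$ over $X$, choose $x\in V$ with the least vanishing order $b_G$ along $G$. Define
\[
v_G(s)=\ord_G(s/x^k)\quad(s\in R_k),\qquad a_G=1+\ord_G\eta_x=A_X(G)-rb_G.
\]
Thus $a_G\leq0$ means that $\Omega$ has a pole along $v_G$. Let $R^{G,c}=\bigoplus_k\{s\in R_k\mid v_G(s)\geq ck\}$. Put
\[
\kappa_n=4\bigl(1-(n/N)^n\bigr).
\]
Then $2<\kappa_n<3$, and $\kappa_n<5/2$ for $n\leq9$.

\begin{lemma}\label{lem:convex}
Let $G$ be a prime divisor over $X$.
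\begin{enumerate}
\item We have $\vol R^{G,a_G/r}\leq\kappa_n$.
\end{enumerate}
Suppose further that $R^{G,0}/\{v_G>0\}$ contains an $n$-dimensional graded subalgebra of volume at least $\varphi>0$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $a_G\leq-1$, then $\varphi\leq4r/N$.
\item If $a_G\leq0$ and $s\in R_i$ has $v_G(s)=w>0$, then
$\varphi w/i\leq\vol R^{G,0}\leq4-\varphi w/i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the Okounkov body of $L$ for a flag beginning with $G$ \cite{LM}, translated so that its first coordinate $u$ records $v_G(s)/k$. Normalize its mass to be $4$. The part $u\geq c$ has mass $\vol R^{G,c}$. The centroid has $u=S_L(G)-b_G\leq a_G/r$. A half-space containing the centroid carries at least the fraction $(n/N)^n$ of the mass \cite{Grunbaum}. This proves (1).

The slice $u=0$ has normalized volume at least $\varphi$. By Brunn--Minkowski, for a given base and mass, a cone has the largest moment about its base. So if the part $u\leq0$ has mass $\mu$, the integral of $-u$ over it is at most $\mu^2/(N\varphi)$. In case (2) this gives $4/r\leq16/(N\varphi)$. In case (3), the part $u\geq0$ contains a cone of height $w/i$ over the slice. That cone has mass at least $\varphi w/i$ and moment at least $(\varphi w/i)^2/(N\varphi)$. As the centroid has $u\leq0$, we get $\mu\geq\varphi w/i$.
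\end{proof}

We will also use the following computation. Let $A$ be a normal graded domain, and let $y\in\Frac A$ be homogeneous of degree two. Let $\mathfrak b=\{b\in A\mid by\in A\}$ be the ideal of its polar divisor. Gauss's lemma gives
\begin{equation}\label{eq:adjoin}
A[y]=A[Y]/\mathfrak b[Y](Y-y),\qquad \vol A[y]=\vol A+\tfrac12\vol(A/\mathfrak b).
\end{equation}
In particular, the volume increases strictly if $y\notin A$.

\subsection{Curve sections}

\begin{lemma}\label{lem:curve}
Let $U\subset V$ with $4\leq p\leq n$, and suppose that $W_U$ has codimension $c\geq2$. Let $B$ be a model with $H^0(B,H)=U$. Let $\Gamma\subset B$ be a general curve section, of genus $g$.
\begin{enumerate}
\item The map $U\to H^0(\Gamma,H)$ is onto, and $h^0(\Gamma,H)=c+2$. If $B\to W_U$ is birational, restriction identifies the quadrics through $W_U$ with those through the image of $\Gamma$.
\item The module $\boldsymbol\omega=\bigoplus_kH^0(B,K_B+(p-2+k)H)$ has the same graded Betti numbers as $\bigoplus_{k\geq0}H^0(\Gamma,K_\Gamma+kH)$. In particular, $\dim\boldsymbol\omega_0=g$.
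\item We have $g\geq1$ and $2+\frac{g-1}g\cdot\frac rn\leq3p/N$.
\item If $g=1$, then $B\to W_U$ is birational, and $\C[U]$ is normal and Gorenstein, with the Betti numbers of an elliptic normal curve of degree $c+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_j$ be a general $j$-dimensional section of $B$. Like $X$, the variety $B$ is rationally connected. Kawamata--Viehweg vanishing then gives $H^i(B_j,\OK)=0$ for $0<i<j$. So sections of $H$ lift from each $B_j$. In the birational case the linear sections of $W_U$ are therefore linearly normal, so quadrics lift too. This proves (1).

By \eqref{eq:forms} and $p<N$, we have $\boldsymbol\omega_{-1}=0$. The restriction
\[
H^0(B_j,K_{B_j}+(j-1+k)H)\to H^0(B_{j-1},K_{B_{j-1}}+(j-2+k)H)
\]
is onto whenever $j-2+k\geq0$, again by vanishing. Descending on $j$, we see that $p-2$ general linear forms are a regular sequence on $\boldsymbol\omega$, with the quotient stated in (2).

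If $g=0$, then $W_U$ has minimal degree $c+1\geq3$. It is a scroll or a cone over the Veronese surface \cite{EH}. A general ruling, or the cone over a general conic, then lies in three independent hyperplanes. This contradicts Lemma~\ref{lem:net}. The inequality in (3) follows from \eqref{eq:forms} and Lemma~\ref{lem:jets}.

If $g=1$, then $\Gamma$ is embedded as an elliptic normal curve. So $B\to W_U$ is birational, and $\boldsymbol\omega$ is cyclic by (2). Thus $\boldsymbol\omega\cong\C[U]$. This ring is Gorenstein and regular in codimension one, hence normal.
\end{proof}

\section{The full-dimensional image}

\begin{proposition}\label{prop:e1}
If $e=1$, then $R$ is a complete intersection of type $(2,4)$ with one generator of degree two, which may be redundant.
\end{proposition}

\begin{proof}
Let $R'=\Lambda$, or $R'=\Lambda[y]$ with $y\in R_2$. We claim that
\begin{equation}\label{eq:large}
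\vol R'>\kappa_n\quad\Longrightarrow\quad(\omega_{R'})_r\neq0.
\end{equation}
Indeed, $\vol R'>2$ forces $\Frac R'=\Frac R$. If $\Omega$ had a pole along a divisor $G$ of the normalization of $\Proj R'$, then $a_G\leq0$ and $R'\subset R^{G,0}$. This contradicts Lemma~\ref{lem:convex}(1). So $\Omega\in\omega_{R'}$.

The hypersurface $W$ has degree $2$, $3$ or $4$. In degree four the Hilbert series give $R=\Lambda$. In degree three, $\omega_\Lambda$ begins in degree $n-1$, contrary to \eqref{eq:large}.

Let $W$ be a quadric, so that $R_2=\Lambda_2\oplus\C y$. If $y\notin\Frac\Lambda$, then $\Lambda\oplus\Lambda y$ has the Hilbert series of $R$, and $y$ satisfies a monic quadratic equation. Otherwise let $\Pi$ be the polar divisor of $y$ on $W$, and put $R'=\Lambda[y]$. By \eqref{eq:adjoin}, $\vol R'=2+\frac12\deg\Pi\leq4$. This exceeds $\kappa_n$: for $n\leq9$ because $\kappa_n<5/2$, and for $n\geq9$ because $\Lambda$ is factorial by Corollary~\ref{cor:rank}, so that $\deg\Pi\geq2$.

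By \eqref{eq:adjoin}, the module $\omega_{R'}=\mathrm{Ext}^1(R',\omega_{\Lambda[Y]})$ is a quotient of $\mathfrak b^{-1}[Y](-n)$. So \eqref{eq:large} gives $|\Pi-2H|\neq\varnothing$. As $\deg\Pi\leq4$, we get $\Pi\sim2H$. Thus $R'$ is cut out in $\Lambda[Y]$ by one quartic, and the Hilbert series give $R'=R$.
\end{proof}

\section{The lower-dimensional image}\label{sec:lower}

A \emph{Stein model} of $W$ is a model whose function field is the algebraic closure of $\C(W)$ in $\C(X)$. Every model of $W$ has $H^0(B,H)=V$, since $|L|$ is complete.

\subsection{Codimension two}

\begin{proposition}\label{prop:e2}
If $e=2$, then $W$ is an intersection of two quadrics and $R=\Lambda[y_1,y_2]/(y_1y_2-f_4)$ for some $f_4\in\Lambda_4$.
\end{proposition}

\begin{proof}
Let $B$ be a Stein model. A form $\omega\in H^0(B,K_B+rH)=\boldsymbol\omega_0$ pulls back to a section of $\Omega_X^{n-1}(rL)\cong T_X$ tangent to the fibers of $X\dashrightarrow W$. Such vector fields belong to the kernel of $\Aut^\circ X\to\mathrm{PGL}(V)$. This kernel is normal in a reductive group, hence reductive. It preserves the affine open sets $\{x\neq0\}$, where its general orbits have dimension at most one. A semisimple group has no affine curve as an orbit, so the identity component is a torus of dimension at most one. By Lemma~\ref{lem:curve}, the torus is $\mathbb G_m$ and $g=1$. Hence $W$ is a normal intersection of two quadrics, and $\C(W)$ is algebraically closed in $\C(X)$.

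Let $\xi$ be the vector field, and let $\mathbb G_m$ act on $R$ fixing $V$. Write $\C(X)=\C(W)(\zeta)$ with $\zeta$ of weight one. The eigenform $\eta_x$ is invariant, because its contraction with $\xi$ is pulled back from $W$. So $a_G=0$ for both divisors $\{\zeta=0\}$ and $\{\zeta=\infty\}$. Neither is a divisor on $X$, since $1=rb_G$ has no integer solution. A pointwise fixed divisor would be one of these two. Thus $\xi$ has no divisorial zero.

Next we show that every prime divisor $\Pi\subset W$ is dominated by a prime divisor of $X$. Choose $B$ so that the strict transform $\Pi'$ is smooth. It is generically finite over $\PP^r$, so $K_{\Pi'}+(r+1)H$ has a nonzero section. By vanishing, this lifts to a section $h\omega$ of $K_B+\Pi'+(r+1)H$. Here $h$ is a rational section of $H$ with a pole along $\Pi$. Suppose that no divisor of $X$ dominates $\Pi$. The pullback of the logarithmic form $h\omega$ then has no residues, so $h\xi$ is regular. Hence $h\in H^0(X,L)=V$, which is absurd. It follows that $R^{\mathbb G_m}=\Lambda$.

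Choose eigenvectors $y_1,y_2$ spanning a complement of $\Lambda_2$ in $R_2$. Their weights are nonzero. Say $y_1$ has weight $w>0$, and take $G=\{\zeta=0\}$. Lemma~\ref{lem:convex}(3) with $\varphi=4$ gives $2w\leq\vol R^{G,0}\leq4-2w$. So $w=1$ and $\vol R^{G,0}=2=\vol\Lambda[y_1]$. By \eqref{eq:adjoin}, $y_2\notin R^{G,0}$. By symmetry its weight is $-1$. Thus $y_1y_2\in\Lambda_4$, and $\Lambda[y_1]\oplus y_2\Lambda[y_2]$ has the Hilbert series of $R$.
\end{proof}

\subsection{Higher codimension}

\begin{proposition}\label{prop:e3}
If $e\geq3$, then $n\leq9$ and $W$ is a cone, possibly with empty vertex, over $\Gr(2,5)$ or over a smooth hyperplane section of $\Gr(2,5)$.
\end{proposition}

\begin{proof}
Write $W$ as a cone over a variety $W_U$ which is not a cone, and let $B$ be a resolution of $W_U$. No element of $V\setminus U$ is algebraic over $\C[U]$, so $H^0(B,H)=U$. We have $p\leq n+2-e$, and $p\geq4$ by Lemma~\ref{lem:jets}. So Lemma~\ref{lem:curve} applies.

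\emph{The case $g=1$, $e=3$.} By \cite{BE}, the ideal of $W_U$ is generated by the Pfaffians of a skew $5\times5$ matrix $(m_{ik})$ of linear forms. Thus $W_U$ is a linear section of $\Gr(2,5)$ and $p\leq7$. Since $2\leq3p/N$, we get $n\leq9$ and $p\geq6$. A singular hyperplane section has the equation $m_{45}=0$ in suitable coordinates. On it, the two triples $(m_{i4})_{i\leq3}$ and $(m_{i5})_{i\leq3}$ are proportional with nonconstant ratio. The forms in one triple then vanish on a common divisor of $X$, contrary to Lemma~\ref{lem:net}. This proves the assertion in this case. The argument applies equally to any subsystem of $V$ satisfying Lemma~\ref{lem:curve} with $g=1$ and $c=3$.

\emph{The case $e=4$.} Here $n\leq8$, and Lemma~\ref{lem:curve}(3) forces $g=1$. Projection from a general point of $W_U$ gives a subsystem with $g=1$ and $c=3$ whose image contains a divisor of degree one. By the previous case, the class group of that image is generated by $H$, a contradiction.

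From now on $e=3$. If $g=2$, Lemma~\ref{lem:curve}(2) gives three independent linear relations $\ell_is_1+\ell_i's_2=0$ between a basis $s_1,s_2$ of $\boldsymbol\omega_0$. The forms $\ell_i$ are independent and vanish on the zeros of $s_2/s_1$. This again contradicts Lemma~\ref{lem:net}.

Let $g\geq3$. Lemma~\ref{lem:curve}(3) gives $n\geq13$, so all quadrics through $W_U$ have rank at least five. One of them defines a factorial ring, in which a second is prime. Hence any three independent ones form a regular sequence. If $\deg W_U\leq7$, Clifford's theorem and Riemann--Roch show that $\deg W_U=7$ and that there are three such quadrics. Their intersection has a linear space of codimension three as its residual component. So they involve at most twelve variables, and $p\leq9$. This contradicts $2\leq3p/N$.

Thus $\deg W_U\geq8$. By B\'ezout's theorem there are at most three independent quadrics through $W_U$. They form a regular sequence, so they have no linear syzygies. This says that the Koszul groups $K_{2,1}(\Gamma,H)$ and $K_{3,1}(\Gamma,H)$ vanish. By Green's duality $K_{i,q}(\Gamma,K_\Gamma,H)^*\cong K_{3-i,2-q}(\Gamma,H)$ \cite{Green} and Lemma~\ref{lem:curve}(2), the module $\boldsymbol\omega$ is generated by a basis $s_1,\dots,s_g$ of $\boldsymbol\omega_0$, with only linear relations. Its support $W_U$ is not a cone. So the coefficients of these relations span $U$.

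Let $D$ be the moving part of the system $\langle s_i\rangle$ on $X$, and put $\sigma=\deg D$. By \eqref{eq:forms},
\begin{equation}\label{eq:sigma}
\sigma\leq3p/N-2\leq1-6/N<r/n.
\end{equation}
So $s\colon X\dashrightarrow\PP^{g-1}$ is dominant by Lemma~\ref{lem:jets}. Let $\mathcal N\subset E_U$ be the saturation of $(s^*\Omega^1_{\PP^{g-1}})(L)$. It has rank $g-1$ and degree at least $g-1-g\sigma$.

Differentiating a relation $\sum\ell_is_i=0$ shows that $\sum s_i\,j^1\ell_i$ lies in $\mathcal N(D)$. By the Euler sequence, the jets $j^1\ell_i$ therefore define a map $(s^*T_{\PP^{g-1}})(-D)\to E_U/\mathcal N$. Compose it with $ds$ and sum over all relations. We obtain a generically surjective map from a sum of copies of $T_X(-D)$ to $E_U/\mathcal N$. So this quotient has slope at least $r/n-\sigma$, and
\[
3p/N\geq\deg E_U\geq g-1-g\sigma+(p-g+1)(r/n-\sigma).
\]
Put $i=N-p\geq2$. By \eqref{eq:sigma}, $1-\sigma\geq3i/N$. Rearranging gives
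\[
\frac{2(p-g+1)}n\geq(p+1)(1-\sigma)-1-\frac{3p}N\geq\frac{(3i-4)p+2i}N\geq\frac{2(p+2)}N\geq\frac{2(p+1)}n,
\]
which is impossible.
\end{proof}

\subsection{The remaining cases}

\begin{proposition}\label{prop:remaining}
The images in Proposition~\ref{prop:e3} do not occur.
\end{proposition}

Suppose that one occurs. Then $7\leq n\leq9$ and $\dim W=n-2$. The variety $W$ is terminal of degree five, and $\Lambda$ is factorial. Put $\K=\Frac\Lambda$, and let $M=(m_{ik})$ be the skew matrix whose Pfaffians define $W$.

\begin{lemma}\label{lem:closed}
The field $\K$ is algebraically closed in $\Frac R$. Every prime divisor of $W$ is dominated by a prime divisor of $X$. Hence $R\cap\K=\Lambda$.
\end{lemma}

\begin{proof}
A Stein model of degree at least two would have $\deg H|_\Gamma\geq10$ and $h^0(\Gamma,H)=5$, so $g\geq6$. This contradicts Lemma~\ref{lem:curve}(3).

Let $b\in\Lambda_i$ be irreducible, and suppose that every component of $\dv_X(b)$ maps into codimension two. Since $W$ is terminal, the pullback of the generator of $\boldsymbol\omega$ vanishes on each component. A component of multiplicity $\mu$ has $S_L\geq\mu/(iN)$, so $\mu\leq iN/r$. The zero divisor in \eqref{eq:forms} thus has degree at least $r/N$. This gives $2+r/N\leq3(n-1)/N$, which is false.
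\end{proof}

Let $x_0,\dots,x_{n+1}$ be a basis of $\mathcal R_1$. Let $\mathcal T$ be the $O$-subalgebra of the polynomial ring $O[1/t][x_0,\dots,x_{n+1}]$ generated by $\mathcal R_1$ and $\mathcal R_2$. Put $T=\mathcal T/t$. It has dimension $n+2$, contains $\Lambda$, and has $T_2=R_2$.

\begin{lemma}\label{lem:T}
After a change of basis in $M$, there are $j\in\{3,4,5\}$, elements $\alpha_k\in\Lambda_2$, and a basis $y_1,\dots,y_5$ of a complement of $\Lambda_2$ in $R_2$, such that
\[
T=\Lambda[y_1,\dots,y_5]\Big/\Bigl(\sum_{k\leq j}m_{ik}y_k+\sum_{k>j}m_{ik}\alpha_k\ \Big|\ 1\leq i\leq5\Bigr).
\]
This ring is a domain.
\end{lemma}

\begin{proof}
Lift $M$ to a skew matrix $\widetilde M$ over $\mathcal R_1$, and write its Pfaffian vector as $t^c\widetilde y$ with $\widetilde y\in\mathcal R_2^5$. The exponent $c\geq1$ is bounded, because $\mathcal R_2/\Sym^2\mathcal R_1$ has finite length. Choose the lift with $c$ maximal. We have $\widetilde M\widetilde y=0$.

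Suppose that the reduction $\bar y$ lies in $\Lambda_2^5$. Then it defines a first-order deformation of $\Lambda$. By the structure theorem \cite{BE}, this deformation is induced by a change $\dot M$ of the matrix. Replacing $\widetilde M$ by $\widetilde M-t^c\dot M$ increases $c$, a contradiction. So we may write $\bar y=(y_1,\dots,y_j,\alpha_{j+1},\dots,\alpha_5)$ with $j\geq1$, and complete the basis. If $j\leq2$, then $m_{21}y_1\in\Lambda$, contrary to Lemma~\ref{lem:closed}.

Thus $T$ is a quotient of the displayed ring $T'$. The fibers of $\Spec T'\to\Spec\Lambda$ are affine $3$-spaces wherever some $m_{ik}$ with $i,k\leq j$ is nonzero. This holds outside codimension two. Outside codimension five, the fibers have dimension at most four.

Now consider the cone $\{zy=\mathrm{Pf}(M),\ My=0\}\subset\Aff^{16}$ over the spinor tenfold, which is Cohen--Macaulay. The scheme $\Spec T'$ is cut out of its product with an affine space by $z=0$, the equations $y_k=\alpha_k$, and at most one linear equation in $M$. Its expected dimension is $n+2$. By the fiber dimensions it is irreducible of that dimension. It is therefore Cohen--Macaulay and generically reduced, hence integral. So $T'=T$.
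\end{proof}

In particular, $\mathsf A=\Spec(T\otimes_\Lambda\K)$ is an affine $3$-space in $\Aff^5_\K$. Its direction depends only on $(m_{ik})_{i,k\leq j}$. These forms map $W$, with irreducible general fibers, onto a smooth variety $\Xi$. For $j=5$ it is $\Gr(2,5)$ or its hyperplane section. For $j=4$ it is $\Gr(2,4)$ or a smooth quadric threefold. For $j=3$ it is $\PP^2$.

In each case $\Xi$ is simply connected with Picard group $\mathbb Z\,\OK(1)$. The linear forms on the direction space form a rank three bundle $\mathcal E$ on $\Xi$, the sum of a dual tautological bundle and $\OK^{5-j}$. It satisfies
\[
c_1(\mathcal E)=\OK(1),\qquad H^0(\Xi,\mathcal E)=\mathsf Y:=\langle y_1,\dots,y_5\rangle.
\]

Let $R'=\Lambda[\mathsf Y]\subset R$ and $Z=\Spec(R'\otimes_\Lambda\K)\subset\mathsf A$. By Lemma~\ref{lem:closed}, $Z$ is geometrically integral. We will use two facts.
\begin{itemize}
\item[(a)] No nonzero element of $\mathsf Y$ is constant on $Z$.
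\item[(b)] If linearly independent $y,y'\in\mathsf Y$ are algebraically dependent on $Z$, then there is no $G$ with $a_G\leq-1$ and $v_G$ trivial on $\Lambda[y,y']$.
\end{itemize}
Fact (a) is Lemma~\ref{lem:closed}. In (b), the ring $\Lambda[y,y']$ is defined over the factorial ring $\Lambda$ by one equation of degree at least three. So its volume is at least $15/4>4r/N$, and Lemma~\ref{lem:convex}(2) applies.

Scale $f$ so that it lies in $\mathcal T\setminus t\mathcal T$, and let $F\in T_4$ be its reduction. It is a nonzero polynomial of degree $\delta\in\{1,2\}$ on $\mathsf A$ which vanishes on $Z$. Its quadratic part $Q$ comes from $\Sym^2\mathsf Y$, so it is a section of $\Sym^2\mathcal E$.

Suppose that $Z$ is a reduced component of $\{F=0\}$. Then $\mathcal T/(f)$ and $\mathcal R$ have the same local ring at its generic point. Hence
\begin{equation}\label{eq:res}
\Omega=\Res(\Omega_T/F),
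\end{equation}
where $\Omega_T$ generates the canonical sheaf on the smooth locus of $\Spec T$.

\begin{lemma}\label{lem:Z}
The polynomial $F$ is irreducible on $\mathsf A$, and $Z=\{F=0\}$.
\end{lemma}

\begin{proof}
By (a), $Z$ is not a point. Suppose that it is a curve along which $\{F=0\}$ is generically smooth. The local ring of $\mathcal T/(f)$ at $Z$ is then two-dimensional and smooth over $O$. The divisor $\Spec R$ is centered there, and $t$ has order one along it. So it is reached by successively blowing up closed points in the smooth locus of the special fiber. After each blowup, the smooth part of the new component is an affine line, along which $\Res(dx/f)$ times a power of $t$ generates the relative canonical sheaf. Therefore $\Omega$ has a double pole at the point at infinity of the last line. This contradicts (b).

Suppose next that $Z$ is a curve in the singular locus of $\{F=0\}$. Let $\mathcal E_1\subset\mathcal E$ be the saturated image of $Q\colon\mathcal E^*\to\mathcal E$. It has rank one or two, and it consists of forms constant on $Z$. By (a) it has no sections. The discriminant of $Q$ shows that $c_1(\mathcal E_1)\geq0$, so the rank is two. If $c_1(\mathcal E_1)\geq1$, then $\mathcal E/\mathcal E_1$ has at most one section, which is impossible. If $c_1(\mathcal E_1)=0$, the discriminant has no zeros, so $Q$ splits. One of its two factors spans a line bundle of nonnegative degree in $\mathcal E_1$. This is impossible too.

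So $Z$ is a surface. Suppose that $F=F'F''$ with linear factors and $Z=\{F'=0\}$. Their linear parts divide $Q$, so they span subsheaves $\OK(c'),\OK(c'')\subset\mathcal E$ with $c'+c''\geq0$. By (a), $c'<0$. So $\OK(c'')$ has two independent sections $y,y'$. On $Z$, both $y'$ and $F''$ are affine functions of $y$. In coordinates $(y,z)$ on $Z$, the relative part of \eqref{eq:res} is a constant multiple of $dy\wedge dz/F''$. It has a double pole along $z=\infty$, contrary to (b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:remaining}]
Over the complement of a codimension two subset of $W$, the scheme $\Proj T$ is an affine bundle. There write $F=JF'$, where $J\in\Lambda_\ell$ and $F'$ has no vertical component. Let $Y\subset W\times\PP^4$ be the closure of the divisor at infinity of $\{F'=0\}$. Let $h$ be the hyperplane class of $\PP^4$, and put $d_i=H^{n-2-i}h^{1+i}\cdot Y$. In the projectivization of $\mathcal E$, the divisor $Y$ has class $\delta h+(4-\ell-2\delta)H$. Hence
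\[
d_0=5\delta,\qquad d_1=5(4-\ell-\delta).
\]

Filter $R'$ by degree in $\mathsf Y$. The associated graded ring maps onto the bihomogeneous coordinate ring of $Y$. Summing its Hilbert polynomial, we find that the elements of $R'_k$ of $\mathsf Y$-degree at most $uk/2$ form an algebra of volume at least
\begin{equation}\label{eq:mass}
\sum_i\frac{d_i}{2^{i+2}}\,\beta_{i+2}(u),\qquad\beta_i(u)=\sum_{l\geq i}\binom nlu^l(1-u)^{n-l}\quad(0<u\leq1).
\end{equation}

\emph{The case $\ell=0$.} Let $G$ be a curve at infinity of $Z$, of multiplicity $\mu$. Then $v_G\geq-\mu$ on $\mathsf Y$. By \eqref{eq:res}, $a_G=1-(4-\delta)\mu\leq-(3-\delta)\mu$. So $R^{G,a_G/r}$ contains the algebra in \eqref{eq:mass} with $u=2(3-\delta)/r$. For $n=7,8,9$ one has
\[
\beta_2(2/r)>0.77,\qquad\beta_3(2/r)>0.49,\qquad\beta_2(4/r)\geq\beta_3(4/r)>0.9.
\]
The volume thus exceeds $\frac52\cdot0.77+\frac54\cdot0.49$ if $\delta=2$, and $\frac{25}8\cdot0.9$ if $\delta=1$. Both numbers exceed $5/2>\kappa_n$. This contradicts Lemma~\ref{lem:convex}(1).

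\emph{The case $\ell>0$.} Let $J_0\in\Lambda_i$ be an irreducible factor of $J$. By Lemma~\ref{lem:closed}, some divisor $G$ of the normalization of $\{F'=0\}$ dominates $\{J_0=0\}$. By \eqref{eq:res}, $a_G\leq0$. Since $R'\subset R^{G,0}$, we get $d_0/4+d_1/8\leq\kappa_n<5/2$. So $\delta=1$ and $d_1\leq5$.

The line at infinity of $Z$ defines a map $W\dashrightarrow\Gr(2,5)$, which is nonconstant by (a). As $d_1\leq5$, its Pl\"ucker coordinates are linear forms, given by a map $\bigwedge^2\mathsf Y\to V$. The kernel of this map contains no decomposable vector. Otherwise two independent elements of $\mathsf Y$ would be affinely dependent on the plane $Z$, which contradicts (b) as in the previous proof. It follows that no Pl\"ucker quadric pulls back to the zero polynomial. The five pulled-back quadrics thus generate the ideal of $W$. So the map presents $W$ as a cone over a linear section of $\Gr(2,5)$, and Schubert calculus gives $(d_0,d_1,d_2)=(5,5,3)$.

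Now $G$ is the affine plane bundle over $\{J_0=0\}$, and $v_G(J_0)=1$. The same count as in \eqref{eq:mass}, over $\{J_0=0\}$, shows that the image of $R'$ on $G$ has volume at least
\[
\varphi=i\bigl(\tfrac54+\tfrac58+\tfrac3{16}\bigr)>2i.
\]
This contradicts Lemma~\ref{lem:convex}(3).
\end{proof}

\section{Comparison with invariant theory}

Let $n\geq7$. Let $\mathsf P$ be the product of the three projective spaces of equations $Q_1,Q_2,F$ on $\PP(1^{n+2},2^2)$. Let $\mathsf P^\circ$ be the locus of regular sequences; its complement has codimension at least two. Let $\mathsf P^K\subset\mathsf P^\circ$ be the open locus of K-semistable $\Q$-Fano fibers.

\begin{proposition}\label{prop:atlas}
The morphism from $\mathsf P^K$ to the K-moduli stack is smooth, and its image is $\mathcal M^K_{\mathrm{quartic}}$. Consequently the latter is a smooth connected component, and every K-semistable quartic limit is of type $(2,2,4)$.
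\end{proposition}

\begin{proof}
Let $X$ be a fiber and put $X^\circ=X\setminus\{x_0=\dots=x_{n+1}=0\}$. On $X^\circ$ the sheaf $\OK(1)$ is invertible. The ideal $(x_0,\dots,x_{n+1})$ has depth at least $n-1\geq4$ in the coordinate ring. So $H^i(X^\circ,\OK(k))=0$ for $i=1,2$ and all $k$. Hence $\OK(1)|_{X^\circ}$ extends over each infinitesimal thickening of a deformation of $X$, and its section ring deforms flatly. The generators and the three equations lift. They define the given deformation of $X$, because its structure sheaf is the direct image of its restriction to $X^\circ$. This proves smoothness.

The image is therefore open, and it lies in $\mathcal M^K_{\mathrm{quartic}}$ because $\mathsf P^K$ is irreducible. By Propositions~\ref{prop:e1}--\ref{prop:remaining} it contains every closed point of $\mathcal M^K_{\mathrm{quartic}}$. So it is the whole stack. Finally, a smoothing lifts to $\mathsf P^K$ after an \'etale base change, so its limiting class is $\OK(1)$.
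\end{proof}

\begin{proposition}\label{prop:invariants}
In sufficiently divisible degrees, the section ring of the CM line bundle $\lambda$ on $\mathcal M^K_{\mathrm{quartic}}$ is $\mathcal I$. A quartic $V(f)$ is K-semistable exactly when some element of $\mathcal I$ of positive degree is nonzero at $f$.
\end{proposition}

\begin{proof}
We first compute $\lambda$ on $\mathsf P^\circ$. Let one equation vary in a general pencil, with fiber class $\pi$. The relative anticanonical class is $rH-\pi$, and $H^{n+3}\pi=1/4$ on the ambient space. The CM degree $-(rH-\pi)^{N}\cdot\mathcal X$ is then $2(n+4)r^n$ for a pencil of quadrics and $3(n+2)r^n$ for a pencil of quartics. So $\lambda$ is a positive multiple of $\OK(a,a,1)$, where $a=\frac{2(n+4)}{3(n+2)}$.

Write $Q_i=\sum b_{ik}y_k-q_i(x)$. Where $\det b\neq0$, the fiber is the quartic $f=F(x,b^{-1}q)$. There are no nonconstant units on this open subset of $\mathsf P$. Hence an invariant $\Psi$ of divisible degree $j$ corresponds to the rational section $(\det b)^{aj}\Psi(f)$ of $\OK(aj,aj,j)$. Along a general arc with $\det b=t$, completing the square gives $f=t^{-2}(q^2+t^2g)$ up to a unit, with $q$ and $g$ general at $t=0$. The order of the section along $\{\det b=0\}$ is therefore
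\[
aj-2j+2\mult_\Sigma\Psi.
\]
It is nonnegative exactly when $\Psi\in\mathcal I_j$. By Proposition~\ref{prop:atlas}, such a $\Psi$ gives a regular section on $\mathcal M^K_{\mathrm{quartic}}$.

Conversely, take a section $\sigma$ of a positive power of $\lambda$ on the stack. Take a pointed curve in $\mathsf P^\circ$ whose general point lies in $\mathsf P^K$. After base change, its special fiber has a K-semistable replacement, on which $\sigma$ is regular. The two orders of $\sigma$ differ by a positive multiple of the difference of the CM degrees. By Theorem~\ref{thm:known}(5), $\sigma$ is regular on the original curve. So it extends to $\mathsf P$. Its restriction to $\{Q_i=y_i\}$ is an invariant $\Psi$, which lies in $\mathcal I$ by the computation above.

Since $\lambda$ is ample on $M^K_{\mathrm{quartic}}$, this space is $\Proj\mathcal I$, and every K-semistable quartic has a nonvanishing section. It remains to treat a quartic $V(f)$ which is not a K-semistable $\Q$-Fano variety. If it is nonreduced, then $f$ is a square, or it is divisible by the square of a linear form and is GIT-unstable. In both cases every $\Psi\in\mathcal I_j$ with $j>0$ vanishes at $f$.

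If $V(f)$ is reduced, it has a test configuration with negative Donaldson--Futaki invariant. In the non-klt case this is Odaka's theorem \cite{Odaka}. Realize it by a one-parameter subgroup $\rho$ acting on a Hilbert scheme, and let $z(t)$ be the arc of a general smoothing of $V(f)$. For $m\gg0$, the arc $\rho(s)z(s^m)$ has the same limit as $\rho(s)z(0)$. Its CM degree differs from that of $z(s^m)$ by a positive multiple of the Donaldson--Futaki invariant. So $z(s^m)$ does not minimize the CM degree. The inequality used above is then strict, and every $\sigma$ vanishes at $f$.
\end{proof}

\section{Limits in dimensions three, four and five}\label{sec:low}

We prove Theorem~\ref{thm:limits}(2) by means of symmetric pencils.

\begin{lemma}\label{lem:equivariant}
Let $\Theta\subset\mathrm{GL}(V)$ be finite, with $\dim V=n+2$. Let $f_t\in\Sym^4V$ be a pencil of invariant forms whose general member is smooth and K-semistable. Suppose that every subrepresentation of $\Sym^2V$ of dimension one or two is spanned by a square. If all K-semistable limits at $t=0$ are of type $(2,2,4)$, then one of them is a hypersurface. Its equation is the limit of $f_t$ with respect to a $\Theta$-stable lattice, after base change.
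\end{lemma}

\begin{proof}
By Theorem~\ref{thm:known}(2) and (4), the quotient pairs have a K-semistable limit. Normalize this family in the function field of the pencil. After a further base change, the cover is unramified over the generic point of the special fiber. Its special fiber is connected and, by inversion of adjunction, klt. It is K-semistable by Theorem~\ref{thm:known}(4).

So we obtain a limit for which $\mathcal R$ is $\Theta$-stable. The kernel of $\Sym^2R_1\to R_2$ is a subrepresentation of dimension at most two. It contains no nonzero square, so it is zero. Hence $R$ is generated in degree one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}(2)]
\emph{The case $n=4$.} Take coordinates $c_1,c_2,c_3\in\C^2$. Let $\gamma\in\mathrm{SL}_2$ have order three and normalize the quaternion group $Q_8$. Let $\Theta$ be generated by the diagonal action of $Q_8$, the sign changes of the $c_i$, and the map $(c_1,c_2,c_3)\mapsto(\gamma c_2,\gamma c_3,\gamma c_1)$. Then $V$ is irreducible. We have
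\[
\Sym^2V=(\Sym^2\C^2\otimes\Sym^2\C^3)\oplus\textstyle\bigwedge^2\C^3.
\]
The first summand has three $Q_8$-isotypic parts, and the second has three isotypic parts for the sign changes. In both summands the parts are permuted transitively. So every subrepresentation has dimension divisible by three. With $b(u_1,u_2)=u_1^4+u_2^4$, the forms
\[
f_0=\sum_{i<k}\det(c_i,c_k)^2,\qquad g=b(c_1)+b(\gamma c_2)+b(\gamma^2c_3)
\]
are invariant, and $g$ is a Fermat quartic. So Lemma~\ref{lem:equivariant} applies to $f_0+tg$. A stable lattice is unique up to scale, and it gives the limit $V(f_0)$. But this fourfold is singular along the Segre threefold $\PP^1\times\PP^2$, so it is not normal.

\emph{The case $n=5$.} Use $f_0+tg+x^4$ and $\Theta\times\mu_4$. The only nonzero subrepresentation of $\Sym^2V$ of dimension at most two is $\C x^2$. Stable lattices give the limits $f_0$, $x^4$ and $f_0+x^4$, and only the last is normal. If it were K-semistable, so would be the pair $(\PP^5,\frac34V(f_0))$, whose anticanonical class is $3H$.

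Blow up the Segre threefold, with exceptional divisor $E$. Its log discrepancy is $1/2$. The class $2H-E$ defines a morphism to $\PP^2$, which gives
\[
\vol(H-uE)=(1-2u)^5+10u(1-2u)^4+10u^2(1-2u)^3\qquad(0\leq u\leq\tfrac12).
\]
Thus $S_{3H}(E)=9/16>1/2$, and the pair is K-unstable.

\emph{The case $n=3$.} Let $V=\Sym^3\C^2\oplus\C x$, and let $\Theta$ be the product of the binary icosahedral group and $\mu_4$. The representation $\Sym^3\C^2$ is irreducible, and its symmetric square has irreducible summands of dimensions $3,3,4$. Let $f_0$ be the discriminant of binary cubics. The surface $V(f_0)$ is singular exactly along the twisted cubic, with transversal cusps. Let $g$ be an invariant quartic restricting to the icosahedral form of degree $12$ on this curve.

The zeros of that form are simple. So near the curve, $f_0+tg$ has the local form $u^2+w^3+t$ or $u^2+w^3+tz$. Hence $f_0+tg+x^4$ is smooth for general $t$, and it is K-stable by \cite{Fujita2}. As before, the only normal limit given by a stable lattice is $f_0+x^4$. It covers the pair $(\PP^3,\frac34V(f_0))$, which is K-unstable by \cite{ADL}: the weighted blowup of the cusps with weights $(3,2)$ has log discrepancy $1/2$ and $S$-invariant $11/16$.

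In each case, Lemma~\ref{lem:equivariant} yields a K-semistable limit which is not of type $(2,2,4)$.
\end{proof}

\end{document}
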